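\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{prop}{Proposition}
\newtheorem{cor}{Corollary}
\newcommand{\C}{\mathbb{C}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\HS}{\mathfrak{S}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\dg}{^\dagger}
\DeclareMathOperator{\tr}{Tr}
\DeclareMathOperator{\re}{Re}
\title{On the universal bulk limit of non-Hermitian Brownian motion}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle

\begin{abstract}
We study the joint evolution of eigenvalues and eigenvectors for Brownian motion on complex $N\times N$ matrices, at the scale of individual eigenvalues. We construct its bulk scaling limit, which is an autonomous diffusion of meromorphic functions with values in Hilbert--Schmidt operators. The poles are non-colliding martingales and form the infinite Ginibre process at each time. The residues give the eigenvector overlaps.

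We prove that this limit is universal. It arises from any deterministic initial matrix satisfying two explicit conditions on traces of at most two resolvents. For an initial matrix with independent identically distributed entries, local equilibrium is reached after time $N^{-1+\delta}$, and the exponent $-1$ is optimal. We also compute the two-time correlation functions of eigenvalues and overlaps of the limit in closed form.
\end{abstract}

\section{Introduction and Motivation.}

Let $B_t$ be an $N\times N$ matrix of independent complex Brownian motions with $\E|B_{t,ij}|^2=t$, let $A$ be a deterministic matrix, and set
\begin{equation}
M_t=A+B_t .
\end{equation}
For $A=0$, the matrix $M_1$ belongs to the complex Ginibre ensemble. Write $\Lambda_i$ for the eigenvalues of $M_t$, $\boldsymbol L_i$ and $\boldsymbol R_i$ for bi-orthogonal left and right eigenvectors, and $\mathcal P_i=\boldsymbol R_i\boldsymbol L_i\dg$ for the spectral projectors. By \cite{BD,GW},
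\begin{equation}\label{sde}
d\Lambda_i=\tr(\mathcal P_i\,dB_t),\qquad d\Lambda_i\,d\bar\Lambda_j=\tr(\mathcal P_i\mathcal P_j\dg)\,dt .
\end{equation}
The numbers $\tr(\mathcal P_i\mathcal P_j\dg)$ are the overlaps of Chalker and Mehlig \cite{CM}. Thus the eigenvalues do not evolve on their own. This coupled motion, studied in \cite{Burda}, led Akemann, Tribe, Tsareas and Zaboronski \cite{ATTZ} to compute conditional expectations of overlaps at a fixed time. They conjectured that their scaling limits are universal, and left the motion itself as an open problem.

The Hermitian theory suggests three questions. There, Dyson's Brownian motion \cite{Dyson} has a bulk limit with infinitely many particles \cite{Spohn}, the local statistics do not depend on the initial matrix, and they set in after a time only slightly longer than $1/N$ \cite{ESY,LSY}. Does the non-Hermitian evolution have a bulk limit? Is it universal? How quickly is it reached? The Hermitian proofs rely on the closed equation for the eigenvalues, which is missing here. We answer all three questions by a different method.

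Most earlier results concern a fixed time. The law of a diagonal overlap was found in \cite{BD,F18} and shown to be universal by Osman \cite{Osman}. Maltsev and Osman \cite{MO} proved that the bulk correlation functions of $M_T$ converge to those of the Ginibre ensemble for $T\geq N^{-1/2+\delta}$, assuming bounds on products of up to three resolvents of $A$. They deduced bulk universality for matrices with i.i.d.\ entries, and suggested that the optimal time is $N^{-1+\delta}$. For $T$ of order one see also \cite{ASS,Zhang}.

For several times, Bourgade, Cipolloni and Huang \cite{BCH} obtained Gaussian space-time fluctuations on all mesoscopic scales. They showed that the limiting eigenvalue field is not Markovian, and asked for the joint law of overlaps at microscopic space-time separation. At that separation, Fyodorov and Lacroix-A-Chez-Toine \cite{FL} derived the two-time density correlation of the Ginibre ensemble by the replica method and conjectured its universality. Other symmetry classes are treated in the same way in \cite{F26}, where a Kac--Rice derivation of the Ginibre formula is also announced. To our knowledge the limit process has not been constructed before, even for $A=0$.

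Our limit is built from an infinite matrix $S-zG+B_t$, where $S$ carries the hard edge singular values and $G$ is Gaussian. The regularised determinant of $S-zG$ is the hard-edge determinant field of Vianna \cite{Vianna}, who obtained it from pencils of two independent random matrices. In that setting $G$ comes from the second matrix. In ours, $z$ multiplies the identity. The main task is to show that the identity, seen between the lowest left and right singular vectors of $M_T-z_0$, acts as an independent Gaussian matrix.

Section \ref{results} states the results. The proofs are in Section \ref{proofs}: the limit is constructed in \ref{setup}, universality is proved in \ref{hard}--\ref{main}, the trajectories are analysed in \ref{paths}, and the corollaries are derived in \ref{pc1}--\ref{pc3}. Section \ref{conc} lists open problems.

Several of our tools are known. The expansion of the determinant in minors also appears in \cite{Vianna}. We use the contour integral for singular values from \cite{BP,DF}, the Burgers equation of \cite{Burda} with the method of characteristics as in \cite{HL,CES}, the symmetry behind the spherical ensemble \cite{Kri}, and moment matching \cite{TV15}. The relevance of singular vector overlaps is a theme of \cite{CEHS}. We add two arguments. One shows that a curve in a Grassmannian associated with $A$ is almost straight. The other shows that the lowest singular vectors can be rotated at random at a negligible cost in total variation.

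\section{Statement and Discussion of Results.}\label{results}

We write $\|\cdot\|$ for the operator norm and $\|\cdot\|_2$ for the Hilbert--Schmidt norm. Let $\HS$ be the space of Hilbert--Schmidt operators on $\ell^2$. Finite matrices are regarded as elements of $\HS$ by padding with zeros.

Let $0<s_1<s_2<\ldots$ be such that $\{s_k^2\}$ is the determinantal process with the Bessel kernel
\begin{equation}\label{bessel}
K_{\rm Bes}(x,x')=\int_0^1J_0(2\sqrt{ux})J_0(2\sqrt{ux'})\,du ,
\end{equation}
and put $S=\mathrm{diag}(s_k)$. Let $G$ be an infinite matrix of standard complex Gaussians and $B_t$ an infinite matrix of complex Brownian motions, all independent. Denote by $Y_n(z,t)$ the upper left $n\times n$ corner of $S-zG+B_t$, and define
\begin{equation}
\Phi_n(z,t)=\frac{\det Y_n(z,t)}{s_1\cdots s_n}\,\bigl(1,\;Y_n(z,t)^{-1}\bigr)\in\C\times\HS .
\end{equation}

\begin{thm}[The limit process]\label{thm1}
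As $n\to\infty$, $\Phi_n$ converges in probability, locally uniformly on $\C\times[0,\infty)$, to a continuous function $\Phi=(F,FR)$ which is entire in $z$. Let $\Xi_t$ be the zero set of $F(\cdot,t)$.
\begin{enumerate}
\item[(i)] The process $(\Xi_t)$ is stationary, reversible and invariant under translations of $\C$. Each $\Xi_t$ is the infinite Ginibre process of intensity $1/\pi$.
\item[(ii)] Almost surely all zeros are simple at all times, and they form continuous trajectories $\lambda_i(t)$, $0\leq t<\infty$.
\item[(iii)] Put $\Pi_i(t)=-\mathrm{Res}_{z=\lambda_i(t)}R(z,t)$ and $O_{ij}(s,t)=\tr(\Pi_i(s)\Pi_j(t)\dg)$. Then
\begin{equation}\label{limsde}
dR(z,t)=-R(z,t)\,dB_t\,R(z,t),\qquad d\lambda_i=\tr(\Pi_i\,dB_t),\qquad d\lambda_i\,d\bar\lambda_j=O_{ij}(t,t)\,dt .
\end{equation}
\end{enumerate}
\end{thm}

So (\ref{sde}) survives at $N=\infty$, and the first equation in (\ref{limsde}) closes it. The particles have no drift. In particular this process differs from the interacting Brownian motions of \cite{Osada}, which have the same invariant law.

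We now let $A$, a point $z_0\in\C$ and a time $T>0$ depend on $N$. Define
\[
H_z=\bigl((A-z)\dg(A-z)+\eta^2\bigr)^{-1},\qquad \tilde H_z=\bigl((A-z)(A-z)\dg+\eta^2\bigr)^{-1},
\]
and drop the subscript when $z=z_0$. We suppose that the equation $\tr H=1/T$ has a solution $\eta>0$, and set
\begin{equation}
\tau=T^2/\eta^2,\qquad \nu=\eta^4\tr H^2 .
\end{equation}
Our assumptions are the following.
\begin{enumerate}
\item[(A)] $\nu$ grows faster than every power of $\log N$.
\item[(B)] There are $N$-dependent numbers $a\geq0$ and $b\in\C$, with $\sigma=a+|b|^2>0$, such that
\begin{equation}\label{B}
|z-z'|^2\bigl(\eta^2\tr(\tilde H_zH_{z'})-a\bigr)\to0,\qquad
\frac{\tr H_z-\tr H}{\sqrt{\tr H^2}}-2\re\bigl(b(z-z_0)\bigr)\to0,
\end{equation}
uniformly for $z,z'$ within distance $r\sigma^{-1/2}$ of $z_0$, for every fixed $r$. Also, $\|A-z_0\|+\sigma^{-1/2}\leq N^C\sqrt T$ for some constant $C$.
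\end{enumerate}
Here $\tau$ is the microscopic time scale and $\sigma/\pi$ is the local density of eigenvalues. One always has $\nu\leq T/\tau$, and the two are comparable if the singular values of $A-z_0$ have a roughly constant density near zero. In that case (A) says that $T$ exceeds $\tau$ by more than logarithmic factors. Condition (B) says that one trace is constant, and another is affine, over a few eigenvalue spacings. The natural choice of constants is
\begin{equation}\label{ab}
a=\eta^2\tr(\tilde HH),\qquad b=\tr\bigl(H^2(A-z_0)\dg\bigr)\big/\sqrt{\tr H^2},
\end{equation}
for which $\sigma$ agrees with the formula of \cite{MO}.

Let $M_T-z_0=U\Sigma V\dg$ be the singular value decomposition, with increasing singular values and with the free phases chosen uniformly at random. The next theorem is our main result.

\begin{thm}[Universality of the bulk dynamics]\label{thm2}
Assume (A) and (B), and put $Y^{(N)}(z,t)=M_{T+\tau t}-z_0-\sigma^{-1/2}z$. There are random polynomials $c_N(z)$, which have no zeros in any fixed disc with probability tending to one, such that
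\begin{equation}
\Phi^{(N)}(z,t)=\frac{\det Y^{(N)}(z,t)}{c_N(z)}\Bigl(1,\;\sqrt\tau\,V\dg Y^{(N)}(z,t)^{-1}U\Bigr)
\end{equation}
converges to $\Phi$ in distribution, in the topology of locally uniform convergence on $\C\times[0,\infty)$.
\end{thm}

The limiting zeros are simple, so zeros and residues are continuous functionals of $\Phi$. Hence the trajectories $\sqrt\sigma(\Lambda_i(T+\tau t)-z_0)$ and the overlaps $\sigma\tau\tr(\mathcal P_i(T+\tau s)\mathcal P_j(T+\tau t)\dg)$ converge jointly, in bounded space-time windows, to $\lambda_i(t)$ and $O_{ij}(s,t)$. This identifies the joint law asked for in \cite{BCH}.

\begin{cor}[Deterministic initial conditions]\label{cor1}
With the choice (\ref{ab}), the conclusion of Theorem \ref{thm2} holds in each of the following cases.
\begin{enumerate}
\item[(i)] $A$ is any matrix with $\|A-z_0\|=O(\sqrt N)$, $T=O(1)$, and $\eta\geq N^{1/3+\delta}$ for some $\delta>0$.
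\item[(ii)] $A$ is normal, $\|A-z_0\|\leq N^C\sqrt T$, and (A) holds.
\end{enumerate}
\end{cor}

For fixed $T$ the usual bulk condition is $\eta\geq c\sqrt N$, so (i) covers the bulk for every initial matrix of norm $O(\sqrt N)$. For $A=0$ and $T=1$ one finds $\sigma=1$, $\tau^{-1}=N-|z_0|^2$ and $\nu=(N-|z_0|^2)^2/N$.

\begin{cor}[Optimal time to local equilibrium]\label{cor2}
Let $X$ have i.i.d.\ entries $\chi$ with all moments finite, $\E\chi=\E\chi^2=0$ and $\E|\chi|^2=1$. Fix $\delta>0$ and let $|z_0|\leq(1-\delta)\sqrt N$.
\begin{enumerate}
\item[(i)] Let $A=X$, $N^{-1+\delta}\leq T\leq1$, $\sigma=(1+T)^{-1}$ and $\tau^{-1}=\sigma(N-\sigma|z_0|^2)$. Then the conditional law of $\Phi^{(N)}$ given $X$ converges in probability to the law of $\Phi$.
\item[(ii)] Let $X(t)$ be either $X+B_t$, or the process in which each entry of $X$ is independently resampled at rate $1/2$. Let $\tau^{-1}=N-|z_0|^2$. For any $t_1,\ldots,t_k\geq0$, the spectra of the matrices $X(\tau t_j)-z_0$ converge jointly in distribution to $\Xi_{t_1},\ldots,\Xi_{t_k}$.
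\end{enumerate}
\end{cor}

Part (i) reaches the time scale suggested in \cite{MO}. Part (ii) proves, for these two dynamics and in the sense of convergence in distribution, the universality conjectured in \cite{FL}. Its one-time case is due to \cite{MO}.

Finally we compute the two-time analogues of the conditional overlaps of \cite{ATTZ}. Let $\rho$, $D_{11}$, $D_{12}$ and $D_{11,22}$ be the densities in $(z,z')$ of
\[
\E\sum_{i,j}w_{ij}\,\delta(z-\lambda_i(0))\,\delta(z'-\lambda_j(t)),
\]
where the weight $w_{ij}$ is $1$, $O_{ii}(0,0)$, $O_{ij}(0,t)$ and $O_{ii}(0,0)O_{jj}(t,t)$ respectively. The terms $i=j$ are included.

\begin{cor}[Exact two-time correlations]\label{cor3}
Let $\psi(u)=(1-e^{-u})/u^2$ and $u=|z-z'|^2$. For almost every $t>0$,
\begin{align*}
\pi^2\rho&=1+\partial_u^2\bigl(u^2\psi(u+t)\bigr),& \pi^2D_{11}&=1+\partial_u\bigl(u\psi(u+t)\bigr),\\
\pi^2D_{12}&=\partial_u\bigl(u\psi(u+t)\bigr),& \pi^2D_{11,22}&=1+\psi(u+t).
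\end{align*}
\end{cor}

The formula for $\rho$ confirms the replica calculation of \cite{FL,F26}. Setting $t=0$ in the other three gives $D_{11}^{(bulk,2)}$ and $D_{12}^{(bulk,2)}$ of \cite{ATTZ} and the correlation of diagonal overlaps of \cite{BD}. For large $u+t$ the last formula gives the decay $(u+t)^{-2}$ found in \cite{BCH}.

Since $\pi^2\rho\not\equiv1$, the configurations $\Xi_0$ and $\Xi_t$ are dependent. By Corollary \ref{cor2}(ii), the spectrum at a time of order $1/N$ therefore still depends on $X$. So the exponent $-1$ in Corollary \ref{cor2}(i) cannot be improved.

\section{Proofs}\label{proofs}

We write $x\lesssim y$ for $x=O(y)$. An event holds with overwhelming probability if it fails with probability $O(N^{-D})$ for every $D$.

\subsection{General set-up. Existence of the limit.}\label{setup}

For a finite matrix $R$ and any matrix $X$, put
\[
\Delta(R,X)=\det(1+RX)\bigl(1,\;(1+RX)^{-1}R\bigr)\in\C\times\HS .
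\]
This is a polynomial in the entries. Its second component is the transposed gradient of the first with respect to $X$. Define also
\begin{equation}\label{kt}
k_t(R,R')=\int_0^\infty e^{-u}\det(1+ut\,R'^\dagger R)\,du .
\end{equation}

\begin{lemma}\label{lem1}
The functions $k_t$ and $\partial_tk_t$ are finite and continuous on $\HS\times\HS$. For every $t_0$, the map $R\mapsto(\Delta(R,B_t))_{t\leq t_0}$ extends to a continuous map from $\HS$ to $L^2\bigl(\mathbb P;C([0,t_0],\C\times\HS)\bigr)$.
\end{lemma}

\begin{proof}
We have $|\det(1+\zeta R'^\dagger R)|^2\leq\det(1+|\zeta|R\dg R)\det(1+|\zeta|R'^\dagger R')$. For any $R_n$ of rank $n$,
\[
\det(1+|\zeta|R\dg R)\leq(1+|\zeta|\|R\|^2)^n\exp\bigl(|\zeta|\|R-R_n\|_2^2\bigr).
\]
So near any point of $\HS\times\HS$ the integrand in (\ref{kt}) is $O(e^{-u/2})$, uniformly for complex $t$ in a given bounded set. This proves the first claim.

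By the Cauchy--Binet formula, $\det(1+RX)=\sum_{|I|=|J|}\det R_{IJ}\det X_{JI}$. Distinct minors of $B_t$ are orthogonal, and a $j\times j$ minor has second moment $j!\,t^j$. Hence the first components of $\Delta(R,B_t)$ and $\Delta(R',B_t)$ have inner product $k_t(R,R')$ in $L^2$. Both components are holomorphic polynomials in $B_t$, so they are martingales. By It\^o's isometry the second components have inner product $\partial_tk_t(R,R')$. The second claim now follows from the first and Doob's inequality.
\end{proof}

Since $K_{\rm Bes}(x,x)\lesssim(1+x)^{-1/2}$, the points $s_k$ have bounded density, and $S^{-1}\in\HS$ almost surely. Let $S_n$ be the $n\times n$ corner of $S$. Then $\Phi_n(z,t)=\Delta(S_n^{-1},B_t-zG)$, and $(B_t-zG)_t$ has the law of $(B_{t+|z|^2})_t$. By Lemma \ref{lem1}, conditionally on $S$, the paths $\Phi_n(z,\cdot)$ converge in $L^2$, uniformly on every circle $|z|=r$. Cauchy's formula gives the convergence stated in Theorem \ref{thm1}. We have $F(0,0)=1$, and the identity
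\begin{equation}\label{markov}
\Phi(z,t)=F(z,0)\,\Delta(R(z,0),B_t),\qquad F(z,0)\neq0,
\end{equation}
passes from the corners to the limit. Claims (i)--(iii) are proved in Section \ref{paths}. They are not used in the proof of Theorem \ref{thm2}.

\medskip
In Sections \ref{hard}--\ref{main} we shift and rescale so that $z_0=0$ and $T=1$. Then
\[
\tr H=1,\qquad\tau=\eta^{-2},\qquad\nu\leq\eta^2\leq N .
\]
We write $\varepsilon=\sigma^{-1/2}$, and $x_1\leq x_2\leq\ldots$ for the singular values of $M_1$.

\subsection{The small singular values}\label{hard}

\begin{lemma}\label{lem2}
If $\nu\to\infty$, the points $\eta^2x_k^2$ form a determinantal process with a kernel equal to $K_{\rm Bes}+O(\nu^{-1/2})$, uniformly on $[0,\nu]^2$.
\end{lemma}

\begin{proof}
We first recall the kernel, cf.\ \cite{BP,DF}. Let $a_j$ be the eigenvalues of $A\dg A$, which by continuity we may take distinct. The points $x_k^2$ form the bi-orthogonal ensemble generated by the polynomials of degree less than $N$ and the functions $w_j(x)=e^{-x-a_j}I_0(2\sqrt{a_jx})$. For a polynomial $p$ put
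\[
\hat p(x)=e^x\int_0^\infty e^{-u}J_0(2\sqrt{ux})\,p(u)\,du .
\]
This maps $u^k$ to the Laguerre polynomial $k!L_k(x)$, and $\int_0^\infty\hat p\,w_j\,dx=p(-a_j)$. So the kernel is $\sum_j\hat p_j(x)w_j(x')$, where the $p_j$ are the Lagrange polynomials for the nodes $-a_j$.

Let $f(u)=-u+\sum_j\log(u+a_j)$. Write the sum over $j$ as a sum of residues at $v=-a_j$, and move the contour to the wedge $\mathcal C=\{\eta^2(1+\varrho e^{\pm2\pi i/3}):\varrho\geq0\}$, oriented upwards. Up to the conjugation factor $e^{x-x'}$, the kernel becomes
\begin{equation}\label{kern}
\int_0^{\eta^2}J_0(2\sqrt{ux})J_0(2\sqrt{ux'})\,du+\int_0^\infty du\int_{\mathcal C}\frac{dv}{2\pi i}\,J_0(2\sqrt{ux})J_0(2\sqrt{vx'})\frac{e^{f(u)-f(v)}}{u-v}.
\end{equation}
The first term comes from the pole at $v=u$, and it rescales to $K_{\rm Bes}$.

The numbers $h_j=\eta^2/(\eta^2+a_j)\in(0,1]$ satisfy $\sum h_j=\eta^2$ and $\sum h_j^2=\nu$. Therefore
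\[
f(\eta^2(1+\zeta))-f(\eta^2)=\sum_j\bigl(\log(1+h_j\zeta)-h_j\zeta\bigr).
\]
For real $\zeta>-1$ this is at most $-c\nu\min(\zeta^2,|\zeta|)$. For $\zeta=\varrho e^{\pm2\pi i/3}$ its real part is at least $c\nu\min(\varrho^2,\varrho)$, because $\log(1-\varrho+\varrho^2)+\varrho$ has derivative $(\varrho+\varrho^2)/(1-\varrho+\varrho^2)$.

Moreover $|J_0(2\sqrt{ux})|\leq1$, and $|J_0(2\sqrt{vx'})|\leq e^{2\sqrt\nu\varrho}$ when $\eta^2x'\leq\nu$. For $u=\eta^2(1+\zeta)$ we have $|u-v|\geq c\eta^2(|\zeta|+\varrho)$. Rescaling $\zeta$ and $\varrho$ by $\nu^{-1/2}$ shows that the second term of (\ref{kern}) is $O(\eta^2\nu^{-1/2})$.
\end{proof}

\subsection{Linearisation at the initial time}\label{lin}

For a matrix $Y$ and $y>0$ let
\begin{equation}
\cG(Y,y)=\begin{pmatrix}y&Y\\-Y\dg&y\end{pmatrix}^{-1}=\begin{pmatrix}\Gamma_1&-Q\dg\\Q&\Gamma_2\end{pmatrix},\qquad g=\tr\Gamma_1=\tr\Gamma_2 ,
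\end{equation}
so that $\Gamma_1=y(YY\dg+y^2)^{-1}$, $\Gamma_2=y(Y\dg Y+y^2)^{-1}$ and $Q=(Y\dg Y+y^2)^{-1}Y\dg$. For a perturbation $W$ such that $1+QW$ is invertible, define
\begin{equation}
\hat W=W(1+QW)^{-1},\qquad Z=\Gamma_1^{1/2}\hat W\Gamma_2^{1/2},\qquad\alpha=-\tr(QZ).
\end{equation}

The matrix $Z$ has a geometric meaning. Let $P(Y)$ be the orthogonal projection of $\C^{2N}$ onto the range of $\binom{y}{Y}$. Its upper left block is $y\Gamma_2$. The columns of
\[
\binom{y}{Y}(Y\dg Y+y^2)^{-1/2}\quad\text{and}\quad\binom{-Y\dg}{y}(YY\dg+y^2)^{-1/2}
\]
are orthonormal bases of this range and of its complement. In these bases the range of $\binom{y}{Y+W}$ is the graph of $Z$. Thus $Z$ is defined whenever $\|P(Y+W)-P(Y)\|<1$, and $\|Z\|$ is small when this norm is small. In the same bases,
\begin{equation}\label{graph}
P(Y+W)-P(Y)=\begin{pmatrix}0&Z\dg\\Z&0\end{pmatrix}+\mathcal E,
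\end{equation}
where $\|\mathcal E\|_2\lesssim\|Z\|\|Z\|_2$ and $\mathcal E$ has trace norm $O(\|Z\|_2^2)$. Direct computation with the two bases gives
\begin{align}
\tfrac12\|P(Y+W)-P(Y)\|_2^2&=\tr\bigl(W\dg\Gamma_1(Y)W\,\Gamma_2(Y+W)\bigr),\label{chord}\\
y\bigl(g(Y+W)-g(Y)\bigr)&=2y\re\alpha+O(\|Z\|_2^2).\label{galpha}
\end{align}

Let $\kappa\leq\nu^{1/10}$ grow faster than every power of $\log N$, and put $\theta=\kappa/\eta$. Since $\tr H=1$,
\[
y-g(A,y)=y(y^2-\eta^2)\tr\bigl(H(A\dg A+y^2)^{-1}\bigr).
\]
So there is $y_0$ with $y_0-g(A,y_0)=\theta$ and $0<y_0/\eta-1\lesssim\kappa/\nu$. With $g_0=g(A,y_0)$ and $\gamma_0=\partial_yg(A,y_0)$ we have
\begin{equation}\label{init}
g_0=(1+o(1))\eta,\qquad|\gamma_0|\leq g_0/y_0,\qquad1-\gamma_0=(2+o(1))\,\nu/\eta^2 .
\end{equation}
Put $y_t=y_0-tg_0$, so that $y_1=\theta$. A subscript $t$ on $Z$, $\alpha$ or $g$ will mean evaluation at $(Y,y)=(M_t,y_t)$. For a family $W(z)$ let
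\begin{equation}
\cK(z,z')=\tr\bigl(Z_0(z')\dg Z_0(z)\bigr)+\frac{\eta^2}{\nu}\,\alpha_0(z)\overline{\alpha_0(z')} .
\end{equation}

\begin{lemma}\label{lem3}
For both of the following families, $Z_0$ is defined on any fixed disc once $N$ is large.
\begin{enumerate}
\item[(i)] If $W(z)=-\varepsilon z$, then $\|Z_0(z)\|\to0$ and $\cK(z,z')\to z\bar z'$, locally uniformly.
\item[(ii)] If $W(z)=z\sqrt\nu\,\eta^{-2}A$, then $\cK$ is locally bounded, uniformly in $N$.
\end{enumerate}
\end{lemma}

\begin{proof}
(i) Passing to a subsequence, let $a\varepsilon^2\to a'$ and $b\varepsilon\to b'$, where $a'+|b'|^2=1$. Put $P_z=P(A-\varepsilon z)$ at $y=y_0$. Replacing $\eta$ by $y_0$ changes $H_z$ and $\tilde H_z$ by factors $1+o(1)$ as quadratic forms. So (\ref{B}) and (\ref{chord}) give, locally uniformly,
\begin{equation}\label{isom}
\|P_z-P_{z'}\|_2^2\to2a'|z-z'|^2 .
\end{equation}
Apply this to the three points $0$, $z$ and $Lz$. By polarisation,
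\[
\bigl\|P_z-P_0-L^{-1}(P_{Lz}-P_0)\bigr\|_2\to0 .
\]
But $\|P_{Lz}-P_0\|\leq1$ and $L$ is arbitrary, so $\|P_z-P_0\|\to0$ locally uniformly. Hence $Z_0(z)$ is defined and holomorphic, and $\|Z_0(z)\|\to0$.

By (\ref{graph}) and (\ref{isom}), $\|Z_0(z)\|_2^2\to a'|z|^2$. Averaging over circles of arbitrarily large radius shows that the Taylor coefficients of $Z_0$ of order two and higher tend to zero. Thus $\tr(Z_0(z')\dg Z_0(z))\to a'z\bar z'$.

Next, (\ref{isom}) applied to the upper left block gives $\eta^4\tr H_{\varepsilon z}^2\lesssim\nu$. So replacing $\eta$ by $y_0$ changes $\tr H_{\varepsilon z}$ by $O(\kappa/\eta^2)=o(\sqrt\nu/\eta^2)$. Now (\ref{galpha}) and the second condition in (\ref{B}) give $\re(\eta\alpha_0(z)/\sqrt\nu-b'z)\to0$. This function of $z$ is the real part of a holomorphic function vanishing at $0$. Hence $\eta\alpha_0(z)/\sqrt\nu\to b'z$, which proves (i).

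(ii) Write $W=cA$, where $|c|\leq|z|\nu^{-1/2}\to0$. All the matrices involved are diagonal in the singular bases of $A$. One finds $\|Z_0\|_2^2\lesssim|c|^2\eta^2\tr H\lesssim1$ and $|\alpha_0|\lesssim|c|\eta\tr H\lesssim\sqrt\nu/\eta$.
\end{proof}

\subsection{Transport along the characteristics}\label{flow}

\begin{prop}\label{prop}
Let $W(z)=zW_1$ with $\|W_1\|\leq N^C$. Suppose that $Z_0$ is defined and $\cK$ is bounded for $|z|,|z'|\leq r$. Then, with overwhelming probability, $g_1=(1+o(1))\eta$, the matrix $Z_1$ is defined on this disc, and uniformly on it
\[
\tr\bigl(Z_1(z')\dg Z_1(z)\bigr)=\cK(z,z')+o(1),\qquad\tr(Z_1\dg Z_1)^2=\tr(Z_0\dg Z_0)^2+o(1).
\]
\end{prop}

\begin{proof}
Fix $z$ and $z'$, and mark the quantities at $z'$ with a prime. Put $\ell=\log N$ and
\[
\beta=g-g_0,\qquad\gamma=\partial_yg,\qquad j_t=1-t\gamma_0,\qquad\gamma^*_t=\gamma_0/j_t .
\]
By (\ref{init}), $j_t/y_t$ is non-decreasing. We will also use
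\begin{equation}\label{ints}
\int_0^1\frac{g_0\,dt}{y_t}\lesssim\ell,\qquad\int_0^1\frac{dt}{y_t^2}\lesssim\frac1\kappa,\qquad\int_0^1\frac{g_0^{1/2}\,dt}{y_t^{3/2}}\lesssim\kappa^{-1/2}.
\end{equation}
We stop all processes when equality first occurs in one of the bounds
\begin{equation}\label{stop}
|\beta|\leq\ell^3/y,\qquad|\gamma-\gamma^*|\leq\ell^5/y^2,\qquad\|Z\|_2^2,\ \|Z'\|_2^2\leq1+\sup|\cK| .
\end{equation}
Until then $g=(1+o(1))g_0$, and $(1+QW)^{-1}=1-Q\hat W$ stays finite. We show that with overwhelming probability no stopping occurs on $[0,1]$.

\emph{Step 1. The equations.} Let $\cB=\left(\begin{smallmatrix}0&B\\-B\dg&0\end{smallmatrix}\right)$ and $\cW=\left(\begin{smallmatrix}0&W\\0&0\end{smallmatrix}\right)$, and regard $Z$ also as an upper right block. The matrix $\cG$ is normal, and its Hermitian part is $\Gamma=\mathrm{diag}(\Gamma_1,\Gamma_2)=y\cG\cG\dg$. So $\cG=y^{-1/2}\Gamma^{1/2}\cU$, where $\cU$ is unitary and commutes with $\Gamma$. Then
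\begin{equation}\label{GW}
\cG^W:=(\cG^{-1}+\cW)^{-1}=\cG-y^{-1}\cU Z\cU ,
\end{equation}
and both diagonal blocks of $\cG^W$ have trace $g+\alpha$. For any block matrix $\Psi$,
\begin{equation}\label{cov}
d\cB\,\Psi\,d\cB=-\mathrm{diag}(\tr\Psi_{22},\tr\Psi_{11})\,dt .
\end{equation}
It\^o's formula therefore gives
\begin{equation}\label{dG}
d\cG^W=-\cG^W\bigl(d\cB+(\beta+\alpha)\,dt\bigr)\cG^W ,
\end{equation}
and the same equation for $\cG$ with $\alpha=0$. Taking traces, and using $\partial_y\cG=-\cG^2$, we obtain
\begin{align}
d\beta&=\gamma\beta\,dt+dm_1,\nonumber\\
d(\gamma-\gamma^*)&=\bigl((\gamma+\gamma^*)(\gamma-\gamma^*)+\beta\,\partial_y\gamma\bigr)dt+dm_2,\label{scal}\\
d\alpha&=\bigl((\gamma+\partial_y\alpha)\alpha+\beta\,\partial_y\alpha\bigr)dt+dm_3,\nonumber
\end{align}
where
\[
dm_1=-\tfrac12\tr(\cG^2d\cB),\qquad dm_2=\tr(\cG^3d\cB),\qquad dm_3=-\tfrac12\tr\bigl(((\cG^W)^2-\cG^2)d\cB\bigr).
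\]
We have $\|\cG\|\leq1/y$, $\|\cG\|_2^2=2g/y$ and, by (\ref{GW}), $\|\cG^W-\cG\|_2\lesssim1/y$. So the quadratic variations of $m_1,m_2,m_3$ grow at rates $O(g_0y^{-3})$, $O(g_0y^{-5})$ and $O(y^{-4})$. Likewise $|\partial_y\gamma|\lesssim g_0y^{-2}$ and $|\partial_y\alpha|\lesssim g_0^{1/2}y^{-3/2}$.

\emph{Step 2. The scalar quantities.} By (\ref{ints}) and (\ref{stop}), the time integrals of $|\gamma-\gamma^*|$ and $|\partial_y\alpha|$ are $o(1)$. The three linear equations (\ref{scal}) thus have integrating factors $j_t$, $j_t^2$ and $j_t$, up to factors $1+o(1)$. After multiplication by these, the martingale parts have quadratic variations at time $t$ of order at most
\[
\ell\,(j_t/y_t)^2,\qquad\ell\,(j_t/y_t)^4,\qquad\kappa^{-1}(j_t/y_t)^2 .
\]
Split $[0,1]$ into $O(\ell)$ intervals on each of which $j_t/y_t$ at most doubles. By the exponential martingale inequality, with overwhelming probability each martingale is at all times bounded by $O(\ell)$ times the square root of the corresponding quantity. Estimating the drifts by (\ref{ints}), we get
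\begin{equation}\label{sol}
|\beta|\lesssim\frac{\ell^{3/2}}{y_t},\qquad|\gamma-\gamma^*|\lesssim\frac{\ell^4}{y_t^2},\qquad\alpha_t=(1+o(1))\frac{\alpha_0}{j_t}+O\Bigl(\frac{\ell^3}{\sqrt\kappa\,y_t}\Bigr).
\end{equation}
This improves the first two bounds in (\ref{stop}). By (\ref{init}),
\begin{equation}\label{jint}
2\int_0^1j_t^{-2}dt=\frac2{1-\gamma_0}=(1+o(1))\frac{\eta^2}\nu .
\end{equation}
As $\cK$ is bounded, $\alpha_0/j_t$ is bounded in $L^2(dt)$. By (\ref{sol}) it differs from $\alpha_t$ by $o(1)$ in that norm.

\emph{Step 3. The traces of $Z$.} The quantities $q=\tr(Z'^\dagger Z)$ and $p=\tr(Z\dg Z)^2$ are functions of $\cG$ alone, since they are traces of products of $\Gamma$, $\cW(1+\cG\cW)^{-1}$ and its adjoint. If $\cG$ is increased by $\Gamma^{1/2}\mathcal X\Gamma^{1/2}$, then $q$ becomes
\begin{equation}\label{incr}
\tr\Bigl[(1+\re\mathcal X)\bigl(Z'(1+\mathcal XZ')^{-1}\bigr)\dg(1+\re\mathcal X)\,Z(1+\mathcal XZ)^{-1}\Bigr],
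\end{equation}
where $\re\mathcal X=(\mathcal X+\mathcal X\dg)/2$. For $p$ one sets $Z'=Z$ and squares the bracket. By (\ref{dG}), It\^o's formula amounts to expanding (\ref{incr}) to second order with
\[
\mathcal X=-y^{-1}\cU(d\cB+\beta\,dt)\,\cU .
\]

The first order terms give a drift $O(|\beta|/y)$ and a martingale whose quadratic variation grows at rate $O(y^{-2})$. By (\ref{ints}), both contribute $o(1)$ with overwhelming probability.

In a second order term, the two factors $\mathcal X$ or $\mathcal X\dg$ cut the cyclic product into two non-empty words in $Z$, $Z'$ and their adjoints. By (\ref{cov}), the term is $y^{-2}dt$ times a sum of products of two traces. Each is the trace of a diagonal block of $\cU^{\pm1}\Psi\,\cU^{\pm1}$, where $\Psi$ is one of the two words. If $\Psi$ has at least two letters, this trace is $O(1)$ by (\ref{stop}). If $\Psi=Z$, it equals $\pm y\alpha$, because
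\[
\cU_{21}\cU_{11}=\cU_{22}\cU_{21}=yQ
\]
and $\cU^{-1}$ differs from $\cU$ only in the sign of the off-diagonal blocks. Hence the terms in which some word has two or more letters are $O((|\alpha|+|\alpha'|)/y+y^{-2})\,dt$. They integrate to $o(1)$ by the Cauchy--Schwarz inequality.

For $p$ there are no other terms. For $q$ there is one more, $\tr(d\Gamma_2\,\hat W'^\dagger d\Gamma_1\,\hat W)$. The martingale parts of $d\Gamma_1$ and $d\Gamma_2$ are
\[
-\Gamma_1\,dB\,Q-Q\dg dB\dg\,\Gamma_1\quad\text{and}\quad-Q\,dB\,\Gamma_2-\Gamma_2\,dB\dg Q\dg ,
\]
so this term equals $2\alpha\bar\alpha'\,dt$. We conclude that
\[
p_t=p_0+o(1),\qquad q_t=q_0+2\alpha_0\bar\alpha_0'\int_0^tj_s^{-2}ds+o(1).
\]
The same holds for the pairs $(z,z)$ and $(z',z')$. By (\ref{jint}) this improves the last bound in (\ref{stop}). So no stopping occurs, and the claims hold for the given $z,z'$.

Finally, take a union bound over a grid of mesh $N^{-C'}$ in the disc. At the grid points $\hat W$ and $(1+QW)^{-1}$ are polynomially bounded. For large $C'$, the resolvent identity extends the claims to the whole disc.
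\end{proof}

\subsection{The proof of Theorem \ref{thm2}}\label{main}

Take $\kappa=\nu^{1/10}$ and $W(z)=-\varepsilon z$, and fix a disc $|z|\leq r$. Bounds in this section hold with probability tending to one. Let $m$ be the number of singular values $x_k\leq\theta$, and let $U_m,V_m$ consist of the corresponding columns $u_k,v_k$ of $U,V$. Put $S^{(N)}=\mathrm{diag}(\eta x_k)_{k\leq m}$ and $\varphi_y(x)=y/(x^2+y^2)$.

For any fixed $L\geq1$ we may use Lemma \ref{lem3} and Proposition \ref{prop} with $\kappa/L$ in place of $\kappa$. They give $\sum_k\varphi_{\theta/L}(x_k)=(1+o(1))\eta$. For $x>\theta$ we have $\varphi_{\theta/L}(x)\leq2\varphi_\theta(x)/L$, and so
\begin{equation}\label{mass}
\sum_{k\leq m}\varphi_{\theta/L}(x_k)=\eta\bigl(1+O(1/L)+o(1)\bigr).
\end{equation}
Taking $L=1$ and then a large fixed $L$, we find
\begin{equation}\label{tail}
\kappa\lesssim m\lesssim\kappa,\qquad\sum_{k>m}(\eta x_k)^{-2}\lesssim1/\kappa .
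\end{equation}
By Lemma \ref{lem2}, the points $\eta x_k$ converge in distribution to the $s_k$, and they have bounded density on $[0,\kappa]$. Hence $(S^{(N)})^{-1}\to S^{-1}$ in distribution in $\HS$.

\subsubsection{Reduction to the lowest singular vectors.}

Let $Q_>=\sum_{k>m}x_k^{-1}v_ku_k\dg$. At $(Y,y)=(M_1,\theta/L)$, the matrix $E=\Gamma_2^{-1/2}(Q_>-Q)\Gamma_1^{-1/2}$ has singular values $x_k/y$ for $k\leq m$ and $y/x_k$ for $k>m$. So $\|E\|\leq L$. Lemma \ref{lem3}(i) and Proposition \ref{prop} give $\|Z\|\to0$ at this point. Therefore $W_>=W(1+Q_>W)^{-1}$ exists on the disc, and
\[
\Gamma_1^{1/2}W_>\Gamma_2^{1/2}=Z(1+EZ)^{-1}.
\]
This matrix has operator norm $o(1)$, and differs from $Z$ by $o(1)$ in $\HS$. With $w_{kl}=u_k\dg W_>v_l$ we obtain, uniformly on the disc,
\begin{equation}\label{gram}
\sum_{k,l}\varphi_{\theta/L}(x_k)\varphi_{\theta/L}(x_l)\,w_{kl}(z)\overline{w_{kl}(z')}\to z\bar z' .
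\end{equation}
Define $K(z)=\eta\,U_m\dg W_>(z)V_m$. Since $\varphi_\theta(x_k)\geq1/(2\theta)$ for $k\leq m$, the case $L=1$ gives
\begin{equation}\label{Kb}
\|K(z)\|_2\lesssim m,\qquad\|K(z)\|=o(m).
\end{equation}

Put $c_N(z)=\det M_1\cdot\det(1+Q_>W(z))$. This polynomial has no zeros in the disc. By Schur's complement formula,
\begin{align*}
\det(M_1+W)&=c_N\det\bigl(1+(S^{(N)})^{-1}K\bigr),\\
(M_1+W)^{-1}&=Q_>-Q_>W_>Q_>+\eta\,(1-Q_>W_>)V_m(S^{(N)}+K)^{-1}U_m\dg(1-W_>Q_>).
\end{align*}
At $y=\theta$ we have $\|Q_>\Gamma_1^{-1/2}\|=\|\Gamma_2^{-1/2}Q_>\|\leq\sqrt{2/\theta}$. Hence $Q_>W_>V_m$ and $U_m\dg W_>Q_>$ have operator norm $o(1)$, and $\|Q_>W_>Q_>\|_2\lesssim\eta/\kappa$. Also $\|Q_>\|_2=o(\eta)$ by (\ref{tail}). Consequently, uniformly on the disc,
\begin{equation}\label{red}
\Phi^{(N)}(z,0)=\Delta\bigl((S^{(N)})^{-1},K(z)\bigr)
\end{equation}
up to a relative error $o(1)$ in the norm of $\C\times\HS$.

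\subsubsection{Random rotation of the lowest singular vectors.}

Let $\Omega_1,\Omega_2$ be independent Haar unitary matrices of size $m$. Replace $U_m$ by $U_m\Omega_1$ and $V_m$ by $V_m\Omega_2$, and call the resulting matrix $M_1^\sharp$. We claim that this changes the law of $(U,\Sigma,V)$ by $o(1)$ in total variation.

The replacement preserves the law of the singular value decomposition of a Ginibre matrix. With respect to that law, ours has density $\mathsf p(M)=\exp(2\re\tr(A\dg M)-\|A\|_2^2)$. So the distance is at most $\E\bigl(1-\mathsf p(M_1^\sharp)/\mathsf p(M_1)\bigr)_+$.

Apply Proposition \ref{prop} to the family of Lemma \ref{lem3}(ii), and use Cauchy's estimate for the derivative of $Z_1$ at $z=0$. This gives $\|\Gamma_1^{1/2}A\Gamma_2^{1/2}\|_2\lesssim\eta^2/\sqrt\nu$ at $y=\theta$, and hence $\|U_m\dg AV_m\|_2\lesssim\theta\eta^2/\sqrt\nu$. Thus
\[
\Bigl|\log\frac{\mathsf p(M_1^\sharp)}{\mathsf p(M_1)}\Bigr|\leq4\theta\sqrt m\,\|U_m\dg AV_m\|_2\lesssim\kappa^{5/2}\nu^{-1/2}\to0,
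\]
which proves the claim. The rotation does not change $Q_>$ or $W_>$. We may therefore replace $K$ in (\ref{red}) by $K^\sharp=\Omega_1\dg K\Omega_2$.

The rotation also determines the size of $K$. By the claim, (\ref{gram}) holds in probability after rotating. The rotated sum is $O(L^2)$ for all $\Omega_1,\Omega_2$, because $\varphi_{\theta/L}\leq L\varphi_\theta$ and $\varphi_\theta$ varies by at most a factor $2$ on $[0,\theta]$. So we may average (\ref{gram}) over $\Omega_1,\Omega_2$.

The averaging replaces the weights with $k\leq m$ by their mean. By (\ref{mass}) and (\ref{tail}), this mean is $(\eta/m)(1+O(1/L)+o(1))\lesssim1/\theta$. The terms with $k>m$ or $l>m$ then contribute $O(1/L)$, by comparison with (\ref{gram}) at $L=1$. Letting $N\to\infty$ and then $L\to\infty$, we obtain in probability
\begin{equation}\label{Kgram}
m^{-2}\tr\bigl(K(z')\dg K(z)\bigr)\to z\bar z' .
\end{equation}

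\subsubsection{The limit at time zero.}

Condition on $(U,\Sigma,V)$ and fix $n$. The first $n$ columns of $\Omega_i$ can be written as $X_i(X_i\dg X_i)^{-1/2}$, where $X_i$ is an $m\times n$ standard Gaussian matrix and $X_i\dg X_i/m\to1$. Given $X_2$, the matrices $m^{-1}X_1\dg K(z)X_2$ are jointly Gaussian with independent rows. Their covariance $m^{-2}X_2\dg K(z')\dg K(z)X_2$ tends to $z\bar z'$ times the identity, by (\ref{Kb}) and (\ref{Kgram}).

Hence the $n\times n$ corner of $K^\sharp(z)$ converges in distribution to that of $-zG$, with $G$ independent of $S$. The convergence is locally uniform in $z$, since the entries are holomorphic with bounded conditional second moments.

It remains to control the rest of the matrix. Write $s_I=\prod_{k\in I}\eta x_k$. Then
\[
\Delta\bigl((S^{(N)})^{-1},K^\sharp\bigr)=\sum_{I\subset\{1,\ldots,m\}}s_I^{-1}\bigl(\det K^\sharp_{II},\ \mathrm{adj}\,K^\sharp_{II}\bigr),
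\]
with the adjugate placed in the block $I\times I$. The terms are conditionally orthogonal, because the rows of $K^\sharp$ can be multiplied by independent phases without changing its law. By Schur orthogonality, a $j\times j$ minor of $K^\sharp$ has second moment
\[
\binom mj^{-2}\tr\wedge^j(K\dg K)\leq j!\,\bigl(e\|K\|_2/m\bigr)^{2j}.
\]
So, uniformly on the disc, the terms with $I\not\subset\{1,\ldots,n\}$ have total conditional second moment at most
\[
\sum_{I\not\subset\{1,\ldots,n\}}|I|!\,C^{|I|}s_I^{-2}=k_C(D,D)-k_C(D_n,D_n),
\]
where $D=(S^{(N)})^{-1}$ and $D_n$ is its $n\times n$ corner. By Lemma \ref{lem1} this tends to zero in probability as $N\to\infty$ and then $n\to\infty$. With Cauchy's formula and (\ref{red}), it follows that $\Phi^{(N)}(\cdot,0)\to\Phi(\cdot,0)$ in distribution, locally uniformly.

\subsubsection{The limit at later times.}

Write $\Phi^{(N)}=(F^{(N)},F^{(N)}R^{(N)})$. The process $\tilde B_t=\eta\,U\dg(B_{1+\tau t}-B_1)V$ is a standard matrix Brownian motion independent of $(U,\Sigma,V)$, and
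\[
\Phi^{(N)}(z,t)=F^{(N)}(z,0)\,\Delta\bigl(R^{(N)}(z,0),\tilde B_t\bigr).
\]
By Skorokhod's theorem we may suppose that $\Phi^{(N)}(\cdot,0)\to\Phi(\cdot,0)$ almost surely, and that $\tilde B$ is the corner of an independent infinite Brownian matrix. On any circle free of zeros of $F(\cdot,0)$, we have $R^{(N)}(z,0)\to R(z,0)$ uniformly in $\HS$. By Lemma \ref{lem1} and (\ref{markov}), $\sup_{t\leq t_0}\|\Phi^{(N)}(z,t)-\Phi(z,t)\|$ tends to zero in conditional $L^2$, uniformly on that circle. Cauchy's formula gives uniform convergence on smaller discs. Theorem \ref{thm2} is proved.

\subsection{The proof of Theorem \ref{thm1}}\label{paths}

We first exhibit a larger symmetry. Let $\mathcal H$ be a complex Hilbert space. Let $G(w)$, $w\in\mathcal H$, be an infinite Gaussian matrix, linear in $w$, whose entries are independent with $\E\,G_{kl}(w)\overline{G_{kl}(w')}=\langle w,w'\rangle$. As in Section \ref{setup},
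\[
F(w)=\lim_{n\to\infty}\det\bigl(1+S_n^{-1}G(w)\bigr)
\]
is entire on every finite-dimensional subspace. Take $\mathcal H\supset\C\mathbf e_0\oplus L^2(0,\infty)$. Then $F(z,t)=F(-z\mathbf e_0+1_{[0,t]})$.

\begin{lemma}\label{lem4}
The law of $F$ is invariant under linear isometries of $\mathcal H$. For every $w_0$, the function $e^{-\langle w,w_0\rangle}F(w+w_0)/F(w_0)$ has the same law as $F(w)$.
\end{lemma}

\begin{proof}
The first claim is clear. For the second we may work in $\C^d$, with $w_0=(c,0,\ldots,0)$ and $c>0$. Let $f_N(\xi)=\det\sum_{j=0}^d\xi_jG_j$, where the $G_j$ are independent $N\times N$ Ginibre matrices. Take the singular value decomposition of $G_0$. Theorem \ref{thm2} for $A=0$ at $z=t=0$, together with Lemma \ref{lem1}, shows that $f_N(1,w/\sqrt N)/f_N(1,0)\to F(w)$ in distribution, locally uniformly.

The law of $f_N$ is invariant under $U(d+1)$. The rotation by $\arctan(c/\sqrt N)$ in the first two coordinates maps $(1,w/\sqrt N)$ to
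\[
\xi_0\Bigl(1,\frac{w+w_0+O(1/N)}{\sqrt N}\Bigr),\qquad\text{where }\ \xi_0^N\to e^{-c^2/2-cw_1}.
\]
Since $f_N$ is homogeneous of degree $N$, the claim follows.
\end{proof}

Thus the law of the zero set of $F$ is invariant under all complex affine isometries. Translations in $z$, time shifts and time reversal are induced by such isometries. Theorem \ref{thm2} with $A=0$ identifies $\Xi_0$ as the infinite Ginibre process. This proves (i).

For the corners, It\^o's formula gives $dF=\tr(FR\,dB)$ and $dR=-R\,dB\,R$. There are no second order terms, as all functions are holomorphic in $B$. The first identity passes to the limit, since the integrands converge in $\HS$ uniformly in time. So for fixed $z$, $F(z,\cdot)$ is a conformal local martingale, that is, a time-changed planar Brownian motion. It starts away from zero and hence never vanishes. The equation for $R$ then passes to the limit too.

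Consider a circle with rational centre and radius, from a rational time until a zero first touches it. The power sums of the zeros inside satisfy
\[
d\sum\lambda_i^k=-\tr\Bigl(\oint kz^{k-1}R(z,t)\frac{dz}{2\pi i}\;dB_t\Bigr),
\]
again by passing to the limit. The discriminant of these zeros is a polynomial in the power sums, so it is a conformal local martingale. By (i) it starts away from zero, and so it never vanishes. Countably many such circles and starting times cover every possible collision. Hence the zeros are always simple. Taking $k=1$ and a circle around a single zero gives the remaining equations in (\ref{limsde}).

It remains to show that no zero escapes to infinity or arrives from infinity. For the Ginibre ensemble the expected density of diagonal overlaps is at most $N/\pi$ \cite[Theorem 1]{ATTZ}. By Theorem \ref{thm2} and Fatou's lemma, for a unit square $\mathcal Q$,
\[
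\E\sum_{\lambda_i(t)\in\mathcal Q}O_{ii}(t,t)\leq1/\pi .
\]
Let $\zeta_i$ be the lifetime of the trajectory starting at $\lambda_i(0)$, and send mass $O_{ii}(t,t)1_{t<\zeta_i}\,dt$ from $\lambda_i(0)$ to $\lambda_i(t)$. By translation invariance, the expected masses leaving and entering $\mathcal Q$ agree. Therefore
\[
\E\sum_{\lambda_i(0)\in\mathcal Q}\int_0^{t_0\wedge\zeta_i}O_{ii}(t,t)\,dt\leq t_0/\pi .
\]
A continuous local martingale with finite quadratic variation converges. Its limit is a simple zero, from which the trajectory continues. Hence $\zeta_i=\infty$.

The same argument with unit masses shows that these trajectories have intensity $1/\pi$ at each fixed time. So they exhaust $\Xi_t$ at all rational times, and by continuity at all times. Theorem \ref{thm1} is proved.

\subsection{Corollary \ref{cor1}}\label{pc1}

We show that (\ref{B}) follows from (A) and the single condition
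\begin{equation}\label{crit}
\tr H^2=o(\sigma^2).
\end{equation}
Together these give $\sigma\eta^2\to\infty$. So on the disc $|z-z_0|\leq r\sigma^{-1/2}$, the matrices $H_z$ and $\tilde H_z$ agree with $H$ and $\tilde H$ up to factors $1+o(1)$ as quadratic forms. This is the first condition in (\ref{B}). Next, $\partial_z\tr H_z=\tr(H_z^2(A-z)\dg)$. All second derivatives of $\tr H_z$ are $O(\tr H^2)$, by H\"older's inequality and $\|(A-z)H_z^{1/2}\|\leq1$. The Taylor remainder is therefore $O(\tr H^2/\sigma)=o(\sqrt{\tr H^2})$, which is the second condition.

In general $\sigma\geq a\geq\eta^2T^{-1}(\|A-z_0\|^2+\eta^2)^{-1}$, which gives the polynomial bound in (B). In case (i), $\eta^2\leq NT$ and $(NT^2)^{-1}\leq\tr H^2\leq(T\eta^2)^{-1}$. Hence $\nu\gtrsim N^{1/3}$ and $\tr H^2/\sigma^2\lesssim N^2/\eta^6\to0$. In case (ii), $\tilde H=H$, so $\tr H^2/\sigma^2\leq1/\nu$. Corollary \ref{cor1} is proved.

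\subsection{Corollary \ref{cor2}}\label{pc2}

We use two published results. Below, $\xi>0$ is arbitrarily small.

The first is the local law \cite{BYY}, \cite[Theorem 5.2]{AEK}. Let $X$ have independent centred entries with common variance $v\in[1/2,2]$ and uniformly bounded moments of each order. Let $|z|\leq(1-\delta')\sqrt{vN}$ with $\delta'>0$ fixed, and $N^{-1/2+\xi}\leq y\leq\sqrt N$. Define $w>0$ by
\[
w=y+v\mathsf g,\qquad\mathsf g=Nw/(w^2+|z|^2).
\]
Then, with overwhelming probability,
\begin{equation}\label{ll}
|g(X-z,y)-\mathsf g|\leq N^\xi/y,\qquad\max_{k,l}\bigl|\cG(X-z,y)_{kl}-\cG(-z,w)_{kl}\bigr|\leq N^{\xi-3/4}y^{-1/2}.
\end{equation}

The second is \cite[Theorem 2.1]{TV08}. Let $X$ have i.i.d.\ entries with a fixed law of finite non-zero variance, and let $D$ be deterministic with polynomially bounded norm. Then the least singular value of $X+D$ exceeds $N^{-C}$ with probability $1-O(N^{-10})$, for some $C$.

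\emph{Step 1. A matrix with a Gaussian component.} Fix a small $\delta_0>0$, and put $T'=N^{-\delta_0}$ and $v=1-T'$. Let $X''$ have i.i.d.\ entries $\omega\chi/v$, where $\omega$ is an independent Bernoulli variable of mean $v^3$. Put $X'=X''+B'_{T'}$, with $B'$ an independent matrix Brownian motion. The entries of $X'$ and $X$ have the same moments up to order three, and their fourth moments differ by $O(N^{-\delta_0})$.

Take $X''$ as the initial matrix and $T'$ as the time. The equation for $\eta$ is $T'g=\eta$. Its deterministic version gives $w=\mathsf g=\sqrt{N-|z_0|^2}$. By (\ref{ll}) and $\|X''\|\lesssim\sqrt N$, Corollary \ref{cor1}(i) applies with probability tending to one, and $\tau^{-1}=(1+o(1))(N-|z_0|^2)$.

To find $\sigma$, let $\eta(z)$ solve the same equation at $z$. Differentiation shows that (\ref{ab}) gives
\[
\sigma=-\partial_{\bar z}\bigl[\tr Q(X''-z,\eta(z))\bigr]\Big|_{z=z_0}.
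\]
The deterministic version of the bracket is $-N\bar z/(w^2+|z|^2)=-\bar z$. The first derivatives in $z$ and $y$ which enter $\sigma$ can be recovered from (\ref{ll}) by finite differences. Indeed, the relative errors in (\ref{ll}) are $O(N^{-1/3})$ here, while second derivatives and denominators cost only fixed powers of $N^{\delta_0}$. So $\sigma\to1$ in probability if $\delta_0$ is small.

\emph{Step 2. Comparison.} In the Brownian case put $X'(t)=X'+B_t$. In the resampling case put $X'(t)=e^{-t/2}(X'+B_{e^t-1})$. By Step 1, claim (ii) holds for $X'(t)$; the factor $e^{-\tau t/2}$ moves eigenvalues by only $O(N^{-1/2})$. At times $O(1/N)$, the mixed moments of an entry of $X(\cdot)$ and of $X'(\cdot)$ agree up to order two. They differ by $O(1/N)$ at order three and by $O(N^{-\delta_0})$ at order four.

We replace the entries one at a time, as in \cite{TV15}. Fix $\delta_1>0$ much smaller than $\delta_0$. The matrix $y\Gamma$ increases with $y$, and $|\partial_y\cG_{kl}|\leq\max_k\Gamma_{kk}/y$. So (\ref{ll}) bounds the entries of $\cG$ by $N^{-1/2+2\delta_1}$ for all $y\geq N^{-1/2-\delta_1}$. This holds for every intermediate matrix and, by the resolvent expansion, also when one entry is changed by at most $N^\xi$.

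Since $y\cG\cG\dg=\Gamma$, a derivative of order $k\geq1$ of $y\cG$ in one entry has trace norm $O(N^{k(-1/2+2\delta_1)})$. Up to constants and signs, the blocks of $P(Y)$ are blocks of $y\cG$. The same bound therefore holds for the derivatives of
\begin{equation}\label{obs}
\mathcal L_y=\log\det(Y\dg Y+y^2),\qquad yg(Y,y),\qquad\|P(Y-z)-P(Y-z')\|_2^2 .
\end{equation}
Consider a bounded smooth function of these quantities, or of their averages over $z$, whose derivatives are bounded by powers of $\log N$. Taylor expansion to fifth order shows that its expectations for $X$ and $X'$ differ by
\begin{equation}\label{cmp}
O\bigl(N^{C\delta_1}(N^{-\delta_0}+N^{-1/2})\bigr)=O(N^{-\delta_0/2}).
\end{equation}

\emph{Step 3. Claim (i).} We may assume $\delta<1/20$. First let $T=N^{-1+\delta}$ and $y=T\sqrt{N-|z_0|^2}$. Apply Lemma \ref{lem3} and Proposition \ref{prop} to the evolution from $X''$ to $X'$, with final scale $y$. By (\ref{graph}), for $Y=X'-z_0$,
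\begin{equation}\label{Piid}
\sup_{|z|,|z'|\leq r}\Bigl|\tfrac12\|P(Y-z)-P(Y-z')\|_2^2-|z-z'|^2\Bigr|\to0\quad\text{in probability}.
\end{equation}
Let $d_i$ run over the deviations in (\ref{Piid}) on a fine grid of polynomial size, taken with both signs. Up to $o(1)$, the supremum equals $(\log N)^{-2}\log\sum_ie^{(\log N)^2d_i}$. So (\ref{cmp}) transfers (\ref{Piid}) to $Y=X-z_0$.

For $A=X$, (\ref{ll}) gives $\eta=(1+o(1))y$ and $\eta^2(\tr H_z-\tr H)=O(N^\xi)$ for $|z-z_0|\leq r$. Comparing $g$ at $\eta$ and $2\eta$ gives $\nu\gtrsim N^\delta$. With (\ref{chord}), this shows that (A) and (B) hold in probability, with $a=1$ and $b=0$. Theorem \ref{thm2} gives the claim.

For larger $T$, apply this to the i.i.d.\ matrix $X+B_{T-N^{-1+\delta}}$, rescaled to unit variance, and average over the Brownian part. This is legitimate because so far we have used only uniform bounds on the moments of the entries.

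\emph{Step 4. Claim (ii).} For a smooth compactly supported $f$, the sum of $f$ over the spectrum of $X(\tau t)-z_0$ is $(4\pi)^{-1}\int\nabla^2f\,\mathcal L_0\,d^2z$, with $Y=X(\tau t)-z_0-z$. By (\ref{cmp}), it suffices to show that the integral of $\mathcal L_y-\mathcal L_0\geq0$ over the support of $f$ tends to zero in probability for both ensembles, where $y=N^{-1/2-\delta_1}$.

Let $x_k$ be the singular values of $Y$, and put $y'=N^{\delta_1/2}y$. With overwhelming probability, (\ref{ll}) gives $\sum_kx_k^{-2}\leq N^\xi(x_1^{-2}+N)$. So $y'g(Y,y')$ is at least $1/2$ when $x_1\leq y'$, and at most $1/4$ when $x_1\geq N^{\delta_1/4}y'$. Lemma \ref{lem2} for $X'$ and (\ref{cmp}) then give $\mathbb P(x_1\leq y')\leq N^{-c}$ for both ensembles.

If $x_1>y'$, then $\mathcal L_y-\mathcal L_0\leq y^2\sum_kx_k^{-2}\lesssim N^{\xi-\delta_1}$. If $N^{-C}\leq x_1\leq y'$, then $\mathcal L_y-\mathcal L_0\leq N^\xi$ by (\ref{ll}). The event $x_1<N^{-C}$ has probability $O(N^{-10})$, by \cite{TV08} for $X$ and by Lemma \ref{lem2} for $X'$. This event and the other exceptional events are negligible by the Cauchy--Schwarz inequality, because $\mathcal L_0$ and $\mathcal L_y$ have norm $O(N^2)$ in $L^2(\mathbb P\otimes d^2z)$ on the support of $f$. Corollary \ref{cor2} is proved.

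\subsection{Corollary \ref{cor3}}\label{pc3}

Let $\Theta(w)=\log|F(w)|^2-|w|^2$. We first check that $\E\,\Theta(w)^2$ is bounded on bounded sets. Put $\mathsf M=\max_{|\zeta|=3}|F(\zeta w)|$. Since $F(0)=1$, the Poisson--Jensen formula bounds the mean of $(\log|F(\zeta w)|)^2$ over $|\zeta|=1$ by $C(\log\mathsf M)^2$. By Cauchy's formula, $\E(\mathsf M^2\mid S)\lesssim k_t(S^{-1},S^{-1})$ for some fixed $t$.

Let $\phi(s)=s^{-3/2}$ for $s\geq1$ and $\phi(s)=1-\log s$ for $s<1$. Then $\log(1+ut/s^2)\lesssim(1+u^{3/4})\phi(s)$, so
\[
\log k_t(S^{-1},S^{-1})\lesssim1+\Bigl(\sum_k\phi(s_k)\Bigr)^4 .
\]
The sum has all moments, since each correlation function of the $s_k$ is bounded. Rotation invariance now gives the required bound.

By Jensen's formula and Theorem \ref{thm1}(i), $\E\,\Theta=0$. By Lemma \ref{lem4},
\[
\E\bigl(\Theta(w)-\Theta(w')\bigr)^2=-2\,\mathsf C(|w-w'|^2)
\]
for some locally bounded function $\mathsf C$. On a complex line the zeros of $F$ form the Ginibre process, whose covariance gives
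\[
(\partial_z\partial_{\bar z})^2\,\mathsf C(|z|^2)=\pi\delta(z)-e^{-|z|^2}.
\]
Away from zero the left side is $(u^2\mathsf C'')''$ with $u=|z|^2$, and $(\partial_z\partial_{\bar z})^2(u\log u)=\pi\delta(z)$. So any function with second derivative $\psi$ is a solution. Radial biharmonic functions on $\C$ are affine in $u$, and hence $\mathsf C''=\psi$.

Restrict $F$ to $\C\times\C^3$, with coordinates $w=(z,\zeta)$, and consider the measures $\mu_{a\bar b}=\pi^{-1}\partial_a\bar\partial_b\log|F|^2$. Then
\begin{equation}\label{mumu}
\pi^2\,\E\,\mu_{a\bar b}(w)\mu_{c\bar d}(w')=\delta_{ab}\delta_{cd}+\partial_a\bar\partial_b\partial_c\bar\partial_d\,\mathsf C(|w-w'|^2).
\end{equation}
The zero set has countably many irreducible components, and the directions that leave one of them invariant form a proper subspace. By rotation invariance, almost surely no component is a union of lines in the $z$ direction. Let $\lambda_i(\zeta)$ be the zeros in $z$, and write $\delta_i=\delta(z-\lambda_i(\zeta))$. For directions $a,b$ in $\C^3$, the Poincar\'e--Lelong formula reads
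\[
\mu_{z\bar z}=\sum_i\delta_i,\qquad\mu_{a\bar z}=-\sum_i\partial_a\lambda_i\,\delta_i,\qquad\mu_{a\bar b}=\sum_i\partial_a\lambda_i\,\overline{\partial_b\lambda_i}\,\delta_i .
\]

For almost every $(\zeta,\zeta')$, (\ref{mumu}) thus holds as an identity of measures in $(z,z')$. Put $t=|\zeta-\zeta'|^2$, and choose orthonormal directions $\mathbf e_1,\mathbf e_2\in\C^3$ orthogonal to $\zeta-\zeta'$. By Lemma \ref{lem4} we may move $\zeta$ to $0$ and $\zeta'$ to $1_{[0,t]}$, with $\mathbf e_1,\mathbf e_2$ orthogonal to $\C\mathbf e_0\oplus L^2(0,\infty)$.

The derivative of $\lambda_i$ along $\mathbf e_a$ is then $\tr(\Pi_iG(\mathbf e_a))$. The matrices $G(\mathbf e_1)$ and $G(\mathbf e_2)$ are independent of each other and of $\Phi$. Averaging over them identifies $\rho$, $D_{11}$, $D_{12}$ and $D_{11,22}$ with the expectations of
\[
\mu_{z\bar z}\,\mu_{z\bar z},\qquad\mu_{1\bar1}\,\mu_{z\bar z},\qquad\mu_{1\bar z}\,\mu_{z\bar1},\qquad\mu_{1\bar1}\,\mu_{2\bar2}.
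\]
The corresponding derivatives in (\ref{mumu}) are $2\psi+4u\psi'+u^2\psi''$, $\psi+u\psi'$, $\psi+u\psi'$ and $\psi$, with $\psi$ and its derivatives evaluated at $u+t$. Corollary \ref{cor3} is proved.

\section{Summary and Open Problems}\label{conc}

We have constructed the bulk limit of the coupled motion of eigenvalues and eigenvectors, and shown that it is universal. For i.i.d.\ initial matrices it is reached on the optimal time scale, up to a factor $N^\delta$. The limit is a section of a random hypersurface in Hilbert space whose law is invariant under complex affine isometries. This explains why the two-time correlations are determined by the static ones and depend on a single function of $|z-z'|^2+t$.

Our convergence is in distribution. Convergence of expectations of overlaps, as in the kernels of \cite{ATTZ}, would need uniform integrability in addition, and we have not proved it. We also expect that (A) can be weakened to $\nu\to\infty$.

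At the spectral edge $\nu$ is of order one, and the rotation of Section \ref{main} is no longer negligible. The dynamical edge limit remains open, as do the real and quaternionic cases. Finally, three space-time points at distinct times do not lie on one complex line in $\mathcal H$. It would be interesting to know whether their correlation functions still have a determinantal structure.

\end{document}
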